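\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\dx}{\,\mathrm{d}}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Lemma}{Lemma}
\newenvironment{Proof}[1][Proof]{\par\noindent\textbf{#1.}~}
  {\hfill$\square$\smallskip\par}

\begin{document}

\title{Isolated primes and the tail of the prime gap distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be large. We prove that a proportion at least $\exp(-e^{C\lambda})$
of the primes $p\le X$ have no other prime within distance $\lambda\log X$,
uniformly for $1\le\lambda\le c\log\log X$. The result is unconditional. It
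gives lower bounds for the proportion of prime-free intervals of length
$\lambda\log X$ and for the moments of the gaps between consecutive primes.
We then show that the double exponential is the exact limit of the sieve.
There are models with any fixed level of distribution, which satisfy the
Hardy--Littlewood asymptotics for all tuples of any fixed size, and in which
the proportion of such gaps is at most $\exp(-e^{c'\lambda})$.
\end{abstract}

\section{Introduction}

Throughout, $X$ is a large parameter, $p_i$ is the $i$-th prime, $\log_j$ is
the $j$-fold iterated logarithm and $\lambda$ is a positive real number. Our
subject is the proportion of primes $p\le X$ that are followed by a gap longer
than $\lambda\log X$, and the way it decays as $\lambda$ grows.

In 1976 Gallagher \cite{Gal} deduced from the Hardy--Littlewood conjectures
that primes in logarithmic intervals obey a Poisson law, so the proportion
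should be about $e^{-\lambda}$. Jha \cite{Jha} has recently studied growing
$\lambda$ under a stronger hypothesis of the same kind. Unconditionally,
Westzynthius \cite{Wes} showed in 1931 that arbitrarily large values of
$\lambda$ occur. His construction, and its refinements up to the work of Ford,
Green, Konyagin, Maynard and Tao \cite{FGKMT}, produce only a sparse set of
gaps.

For a long time positive proportions were known only for small $\lambda$. In
1987 Cheer and Goldston \cite{CG} found a positive proportion of prime-free
intervals slightly longer than the average gap. Bazzanella, Languasco and
Zaccagnini \cite{BLZ} reached $\lambda=1.145358\dots$ for intervals starting
at an integer, and every $\lambda<0.579038\dots$ for intervals starting at a
prime.

In 2026 OpenAI \cite{OAIdens} obtained a positive proportion for every fixed
$\lambda$. There $\lambda$ is fixed before $X$ tends to infinity, and the
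theorem gives no estimate for the proportion. Lau \cite{Lau} adapted the method
to show, under the Elliott--Halberstam conjecture, that every window contains a
positive proportion of the normalized gaps. In a second paper \cite{OAIlong},
OpenAI found gaps of length
$\gg\log X(\log_2X)^2\log_4X/(\log_3X)^2$; see \cite{Fre} for a survey.

Here we give a lower bound for the proportion that is explicit in $\lambda$ and
uniform up to $\lambda\asymp\log_2X$ (Theorem \ref{main}). It controls the gaps
on both sides of a prime. Corollaries \ref{empty} and \ref{moments} apply it to
prime-free intervals and to moments. The bound falls far short of the
conjectured $e^{-\lambda}$, but Theorem \ref{limit} shows that its shape is the
best that sieve information can give.

For $H>0$ we define
\[
\A(H)=\{p\in(X/2,X]:\ p\text{ is the only prime in }[p-H,p+H]\},
\]
\[
\B(H)=\{m\in[1,X]\cap\Z:\ \text{there is no prime in }(m,m+H]\}.
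\]
The letters $c$ and $C$ denote positive absolute constants, which may differ
from one statement to the next.

\begin{Theorem}\label{main}
For all sufficiently large $X$ and all $\lambda$ with
$1\le\lambda\le c\log_2X$, we have
\[
|\A(\lambda\log X)|\ \ge\ \exp\bigl(-e^{C\lambda}\bigr)\frac{X}{\log X}.
\]
\end{Theorem}

For fixed $\lambda$ this contains the theorem of \cite{OAIdens}, and it shows
that a positive proportion of the primes lie between two long gaps. At the
other end of the range it shows that, for each small $\epsilon>0$, at least
$X\exp(-(\log X)^\epsilon)$ primes up to $X$ are at distance
$\gg\epsilon\log X\log_2X$ from every other prime. These gaps are longer than
those of \cite{FGKMT} and shorter than those of \cite{OAIlong}. The proof does
not use the Erd\H{o}s--Rankin construction.

\begin{Corollary}\label{empty}
For all sufficiently large $X$ and $1\le\lambda\le c\log_2X$, we have
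\[
|\B(\lambda\log X)|\ge\exp\bigl(-e^{C\lambda}\bigr)X .
\]
\end{Corollary}

\begin{Corollary}\label{moments}
For all sufficiently large $X$ and $2\le\alpha\le(\log X)^c$, we have
\[
\sum_{p_i\le X}(p_{i+1}-p_i)^\alpha\ \ge\ (c\log\alpha)^\alpha\,X(\log X)^{\alpha-1}.
\]
\end{Corollary}

For fixed $\alpha$ the Poisson law predicts the constant $\Gamma(\alpha+1)$.

To state the second theorem we need a model for the information that a sieve
uses. Put $z=X^{e^{-\gamma}}$ and $\Pi=\prod_{p\le z}p$, and call an integer
\emph{sifted} if it is coprime to $\Pi$. An integer in $(z,2X]$ is sifted
exactly when it is prime. Let $\Pp$ be the uniform probability measure for
$n\in\Z/\Pi\Z$. By Mertens' theorem, the $\Pp$-probability that $n+h$ is sifted
for all $h$ in a fixed admissible set is asymptotic to the Hardy--Littlewood
prediction (compare \cite{BFT}).

Let $A\ge1$. A family of probability measures $\mm=\mm_X$ on $\Z/\Pi\Z$
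\emph{has order $A$} if, for every fixed $B>0$,
\begin{equation}\label{order}
\mm(\mathcal E)=\bigl(1+O((\log X)^{-B})\bigr)\,\Pp(\mathcal E)
\end{equation}
uniformly for all the events
\[
\mathcal E=\{n\equiv\ell\ (\mathrm{mod}\ q),\ \text{and }n+h
\text{ is sifted for every }h\in\mathcal H\},
\]
where $q\mid\Pi$, $q\le X^A$, $\ell\in\Z$, and $\mathcal H$ is a set of at most
$A$ integers of absolute value at most $(\log X)^2$. Thus $\mm$ satisfies
analogues of the Elliott--Halberstam conjecture and of the Hardy--Littlewood
conjecture for tuples of size at most $A$, even in progressions to moduli up
to $X^A$. Let $\mathcal V_\lambda$ be the event that $n+h$ is not sifted for
any $1\le h\le\lambda\log X$.

\begin{Theorem}\label{limit}
Fix $A\ge1$ and $\lambda\ge CA$. Every family of order $A$ satisfies, for large
$X$,
\[
\mm(\mathcal V_\lambda\mid n\text{ sifted})\ge\exp\bigl(-e^{C\lambda}\bigr).
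\]
Conversely, there is a family of order $A$ for which, for large $X$, both
$\mm(\mathcal V_\lambda)$ and $\mm(\mathcal V_\lambda\mid n\text{ sifted})$ are
at most
\[
\exp\bigl(-\lambda e^{c\lambda/A}\bigr).
\]
\end{Theorem}

So, for each fixed $A$, the best lower bound $\delta(\lambda)$ that follows
from \eqref{order} satisfies $\log\log(1/\delta(\lambda))\asymp_A\lambda$ as
$\lambda\to\infty$. To deduce a bound of Poisson order $e^{-O(\lambda)}$ from
\eqref{order}, one needs $A\gg\lambda$. Like Selberg's parity examples, Theorem
\ref{limit} concerns a class of arguments. It gives no upper bound for the
primes themselves, and it does not cover arguments that use other information.

The idea of suppressing primes with the square of a signed sum over sets of
shifts is due to OpenAI \cite{OAIdens,OAIlong}. It builds on Maynard's sieve
\cite{May} and uses his profile $1/u$. Our weight is a smoothed form of the one
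in \cite{OAIlong}, with the divisors bounded below. We apply it directly on the
primes. The main new estimate is a fourth moment bound that is uniform in
$\lambda$ (Lemma \ref{fourth}); for the effect of smoothing on such moments see
\cite{GKM}. In Theorem \ref{limit} we use the symmetrization of Minsky and
Papert \cite{MP}. The removal of unwanted mass by corrections with vanishing
moments is in the spirit of Razborov and Sherstov \cite{RS}.

\section{Main Lemmas}

We quote three standard results. Let $\pi^*$ be the number of primes in
$(X/2,X]$, and put
\[
E(q)=\max_{(\ell,q)=1}\Bigl|\#\{X/2<p\le X:\ p\equiv\ell\ (\mathrm{mod}\ q)\}
-\frac{\pi^*}{\varphi(q)}\Bigr|.
\]
The first is the Bombieri--Vinogradov theorem with the exceptional modulus
removed.

\begin{Lemma}[{\cite[Chapter 28]{Dav}, \cite[proof of Lemma 7.2]{FGKMT}}]\label{BV}
There is an absolute constant $c_0>0$ such that for every large $X$ there is a
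prime $p_0$ with
\[
\sum_{q\le X^{1/3},\ p_0\nmid q}E(q)\ll X\exp\bigl(-c_0\sqrt{\log X}\bigr).
\]
\end{Lemma}

\begin{Lemma}[{The linear sieve, \cite[Chapters 3 and 8]{HR}}]\label{sieve}
Let $y$ be large and $Y\ge y^3$. Remove one residue class modulo each prime
$p\le y$ from an interval of length $Y$. Then $\asymp Y/\log y$ integers
remain, uniformly in the interval and the classes. The upper bound also holds
if one prime is left out.
\end{Lemma}

\begin{Lemma}[{\cite[Chapter 3]{HR}}]\label{selberg}
For every integer $Q\ge1$ and every $R\ge1$,
\[
\sum_{r\le R,\ (r,Q)=1}\frac{\mu^2(r)}{\varphi(r)}\ge\frac{\varphi(Q)}{Q}\log R .
\]
\end{Lemma}

\section{Proof of Theorem \ref{main} and Corollaries \ref{empty} and \ref{moments}}

We set
\[
L=\log X,\qquad Z=\frac{L}{\log L},\qquad H=\lambda L,\qquad
\theta=\frac1{40},\qquad K=e^{\kappa\lambda},
\]
where $\kappa$ is a large absolute constant. We take $c=1/(20\kappa)$ in
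Theorem \ref{main}, so that $K\le L^{1/20}$. In this section implied constants
are absolute and independent of $\kappa$, and $X$ is large in terms of
$\kappa$.

Let $W\le\exp(2L^{1/3})$ be the product of the primes up to $L^{1/3}$ other
than $p_0$. Fix a reduced class $n_0$ modulo $W$, and put
\[
S=\{h\in\Z:\ 0<|h|\le H,\ (n_0+h,W)=1\},\qquad k=|S|.
\]
By Lemma \ref{sieve} we have $k\ll\lambda Z$, and in particular $k\le L^2$. A
prime $n\in(X/2,X]$ with $n\equiv n_0\pmod W$ belongs to $\A(H)$ as soon as
$n+h$ is composite for every $h\in S$.

Let $\mathcal P$ be the set of primes in $(L^5,X^\theta]$ other than $p_0$, and
let $\mathcal N$ be the set of squarefree products of these primes, including
$1$. For $r\in\mathcal N$ write
\[
g(r)=\prod_{p\mid r}\frac1{p-2},\qquad u(r)=\frac{\log r}{L}.
\]
Mertens' theorem gives the upper bound, and Lemma \ref{selberg} with
$Q=p_0\prod_{p\le L^5}p$ gives the lower bound, in
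\begin{equation}\label{G}
G(t):=\sum_{r\in\mathcal N,\ u(r)\le t}g(r)\asymp tZ\qquad(1/K\le t\le\theta).
\end{equation}

Choose a smooth function $f$ supported in $[1/K,\theta]$, with
$0\le f(u)\le1/u$ there, with $f(u)=1/u$ on $[2/K,\theta/2]$, and with
$f^{(j)}\ll K^{j+1}$ for $j\le258$. By \eqref{G} and partial summation,
\begin{equation}\label{D}
D:=\sum_{r\in\mathcal N}g(r)f(u(r))\gg Z\log K=\kappa\lambda Z .
\end{equation}
Define $a(1)=1$ and $a(r)=-f(u(r))/D$ for $r\in\mathcal N$, $r>1$. Then
$|a(r)|\le K/Z\le1$ for $r>1$, and
\begin{equation}\label{aprop}
\sum_r a(r)g(r)=0,\qquad \sum_r|a(r)|g(r)=2,\qquad
\sum_{r:\ p\mid r}|a(r)|g(r)\ll\frac Kp\quad(p\in\mathcal P).
\end{equation}
The last bound holds because the sum is at most $(K/Z)g(p)G(\theta)$.

Let $m=\lceil256K\rceil+2$. Let $\chi$ be the convolution of the indicator of
$[-5\theta/2,5\theta/2]$ with $m$ copies of the uniform probability density on
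$[-\theta/(2m),\theta/(2m)]$. Then $0\le\chi\le1$, $\chi=1$ on
$[-2\theta,2\theta]$, and $\chi=0$ outside $[-3\theta,3\theta]$. We write
$f(u)=\int\widehat f(t)e^{-itu}\dx t$, and likewise for $\chi$. Since
$|\widehat\chi(t)|\le\min\bigl(1,(2m/(\theta|t|))^m\bigr)$, we have
\begin{equation}\label{fourier}
\int|\widehat f(t)|(1+|t|)^{256}\dx t\le K^{O(1)},\qquad
\int|\widehat\chi(t)|(1+|t|)^{256K}\dx t\le K^{O(K)}.
\end{equation}

For $p\in\mathcal P$ put $\psi_p(n)=-1$ if $p\mid n$, and $\psi_p(n)=g(p)$
otherwise. The symbol $\rr=(r_h)_{h\in S}$ denotes a tuple of pairwise coprime
elements of $\mathcal N$, and we put
\[
q(\rr)=\prod_{h}r_h,\qquad u(\rr)=\sum_hu(r_h),\qquad
a(\rr)=\prod_ha(r_h),\qquad
\Psi_\rr(n)=\prod_{h}\prod_{p\mid r_h}\psi_p(n+h).
\]
Our weight is the square of
\[
F(n)=\sum_\rr\chi(u(\rr))\,a(\rr)\,\Psi_\rr(n).
\]

We also need a function $F_h$ that agrees with $F$ when $n+h$ is prime and is
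small on average. Fix $h\in S$, and let $\rr'$ run over the tuples indexed by
$S\setminus\{h\}$. Put
\[
b(\rr')=\sum_{(r,q(\rr'))=1}a(r)g(r)\chi\bigl(u(\rr')+u(r)\bigr),\qquad
G^*(\rr')=\sum_{\substack{r\le X^\theta\\ (r,q(\rr'))=1}}g(r),
\]
\[
F_h(n)=\sum_{\rr'}\frac{a(\rr')b(\rr')}{G^*(\rr')}
\sum_{\substack{r\le X^\theta\\ (r,q(\rr'))=1}}\Psi_{(\rr',r)}(n).
\]
Here $r\in\mathcal N$, and $r$ occupies the coordinate $h$. If $n+h$ has no
prime factor in $\mathcal P$, then $\Psi_{(\rr',r)}(n)=g(r)\Psi_{\rr'}(n)$. In
that case
\begin{equation}\label{agree}
F(n)=\sum_{\rr'}a(\rr')b(\rr')\Psi_{\rr'}(n)=F_h(n).
\end{equation}

In this section $\E$ denotes the average over the reduced classes $n$ modulo
$\prod_{p\in\mathcal P}p$. For each $p\in\mathcal P$ the events $p\mid n+h$,
$h\in S$, are disjoint and have probability $1/(p-1)$. Different primes are
independent.

\begin{Lemma}\label{orth}
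If the real numbers $\xi(\rr)$ vanish for $q(\rr)>X$, then
\[
\E\Bigl(\sum_\rr\xi(\rr)\Psi_\rr\Bigr)^2=\bigl(1+O(L^{-1})\bigr)\sum_\rr\xi(\rr)^2g(q(\rr)).
\]
\end{Lemma}
\begin{Proof}
A direct computation gives, for distinct $h,h'\in S$,
\[
\E\psi_p(n+h)=0,\qquad\E\psi_p(n+h)^2=g(p),\qquad
\E\psi_p(n+h)\psi_p(n+h')=-g(p)^2 .
\]
Hence tuples with different values of $q(\rr)$ are orthogonal. The Gram matrix
of the $k$ functions $\psi_p(n+h)$ has eigenvalues
$g(p)(1+O(k/p))=g(p)(1+O(L^{-3}))$. The tuples with $q(\rr)=q$ correspond to
the assignments of the primes dividing $q$ to elements of $S$. Their Gram
matrix is therefore the tensor product of these matrices over $p\mid q$. It has
at most $L$ factors, so its eigenvalues are $g(q)(1+O(L^{-1}))$.
\end{Proof}

\begin{Lemma}\label{second}
We have $\E F^2-\sum_{h\in S}\E F_h^2\ge1/3$.
\end{Lemma}
\begin{Proof}
Put $V=\sum_ra(r)^2g(r)\ge1$. Let $R_h$, $h\in S$, be independent random
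elements of $\mathcal N$, each equal to $r$ with probability $a(r)^2g(r)/V$,
and let $\Sigma=\sum_hu(R_h)$. We use $uf(u)\le1$, \eqref{G} and \eqref{D}. The
mean of $\Sigma$ is at most $k/D\ll1/\kappa$, and its variance is at most
$kG(\theta)/D^2\ll1/(\kappa^2\lambda)$. For large $\kappa$, Chebyshev's
inequality gives
\begin{equation}\label{cheb}
\mathrm{Prob}(\Sigma>\theta)\ll\frac1{\kappa^2\lambda}.
\end{equation}
By \eqref{aprop}, the $R_h$ fail to be pairwise coprime with probability
$\ll k^2K^2\sum_{p>L^5}p^{-2}=o(1)$. Lemma \ref{orth} now gives
$\E F^2\ge V^k/2$.

Next fix $h$. We always have $|b(\rr')|\le2$, and $b(\rr')=0$ if
$u(\rr')>3\theta$. For $u(\rr')\le3\theta$ the integer $q(\rr')$ has at most
$L$ prime factors, so
\[
G^*(\rr')\ge G(\theta)\Bigl(1-\sum_{p\mid q(\rr')}g(p)\Bigr)\gg Z .
\]
If $u(\rr')\le\theta$, then $\chi=1$ in every nonzero term of $b(\rr')$. By the
first and third parts of \eqref{aprop}, in this case
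\[
|b(\rr')|\le\sum_{p\mid q(\rr')}\ \sum_{r:\ p\mid r}|a(r)|g(r)\le L^{-1}.
\]
Lemma \ref{orth} and \eqref{cheb} therefore give
\[
\E F_h^2\le2\sum_{\rr'}\frac{a(\rr')^2g(q(\rr'))\,b(\rr')^2}{G^*(\rr')}
\ll\frac{V^{k-1}}{Z}\bigl(L^{-2}+\mathrm{Prob}(\Sigma>\theta)\bigr)
\ll\frac{V^k}{\kappa^2\lambda Z}.
\]
Since $k\ll\lambda Z$, the sum over $h$ is at most $V^k/8$ when $\kappa$ is
large. The lemma follows because $V\ge1$.
\end{Proof}

The next bound contains no power of $L$. This is what yields a positive
proportion.

\begin{Lemma}\label{fourth}
We have $\E F^4\le\exp(K^2)$.
\end{Lemma}
\begin{Proof}
For $U\subseteq S$ let $F_U$ be the part of $F$ with $\{h:r_h>1\}=U$. Each
$r_h>1$ that contributes has $u(r_h)\ge1/K$, so $F_U=0$ for $|U|>K$. Let
$|U|\le K$. Since $f(0)=0$, Fourier inversion gives
\[
F_U(n)=(-D)^{-|U|}\int\widehat\chi(t)\prod_{h\in U}\widehat f(t_h)
\prod_{p\in\mathcal P}\Bigl(1+\sum_{h\in U}p^{-i(t+t_h)/L}\psi_p(n+h)\Bigr)
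\dx t\prod_{h\in U}\dx t_h .
\]
Put $\tau_h=(1+|t|)(1+|t_h|)$ and $\eta_p(\tau)=\min(2,\tau\log p/L)$.

If $p$ divides none of the $n+h$ with $h\in U$, the factor at $p$ has modulus
at most $(1+g(p))^{|U|}$. Otherwise $p\mid n+h$ for exactly one $h\in U$. The
modulus is then at most $\eta_p(\tau_h)+Kg(p)\le2\eta_p(\tau_h)$, because
$Kg(p)\le\log p/L$. We have $\prod_{p\in\mathcal P}(1+g(p))\ll Z$, so by
\eqref{D} this product is at most $D$ for large $\kappa$. Consequently
\begin{equation}\label{pointwise}
|F_U(n)|\le\int|\widehat\chi(t)|\prod_{h\in U}\Bigl(|\widehat f(t_h)|
\prod_{p\in\mathcal P,\ p\mid n+h}2\eta_p(\tau_h)\Bigr)\dx t\prod_{h\in U}\dx t_h .
\end{equation}

Now take four sets $U_1,\dots,U_4$ of size at most $K$, let $U$ be their union,
and multiply the four bounds \eqref{pointwise}. For $h\in U$ let $\tau_h^*$ be
the product of the (at most four) quantities $\tau_h$ attached to $h$. Since
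$2\eta_p\le4$, a prime $p\mid n+h$ contributes at most $128\eta_p(\tau_h^*)$.
Moreover
\begin{align*}
\E\prod_{h\in U}\ \prod_{p\in\mathcal P,\ p\mid n+h}128\eta_p(\tau_h^*)
&=\prod_{p\in\mathcal P}\Bigl(1+\sum_{h\in U}\frac{128\eta_p(\tau_h^*)-1}{p-1}\Bigr)\\
&\le\prod_{h\in U}\exp\Bigl(\sum_{p\in\mathcal P}\frac{128\eta_p(\tau_h^*)-1}{p-1}\Bigr).
\end{align*}
By Mertens' estimates, for $\tau\ge1$,
\[
\sum_{p\in\mathcal P}\frac1{p-1}=\log Z+O(1),\qquad
\sum_{p\in\mathcal P}\frac{\eta_p(\tau)}{p-1}\le2\log\tau+O(1).
\]
For the second bound, split the sum at $X^{1/\tau}$. Each $h\in U$ thus
contributes a factor $\ll(\tau_h^*)^{256}/Z$. Integrating by means of
\eqref{fourier}, we obtain
\[
\E|F_{U_1}F_{U_2}F_{U_3}F_{U_4}|\le K^{O(K)}Z^{-|U|}.
\]
A given $U$ is the union of $15^{|U|}$ quadruples. Hence
\[
\E F^4\le K^{O(K)}(1+15/Z)^k\le K^{O(K)}e^{O(\lambda)}\le\exp(K^2)
\]
for large $\kappa$.
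\end{Proof}

The last lemma passes from the average $\E$ to the primes. We write $\sum^*$
for a sum over the primes $n\in(X/2,X]$ with $n\equiv n_0\pmod W$.

\begin{Lemma}\label{transfer}
If $\Phi$ is one of $F^2$, $F^4$ and $F_h^2$, then
\[
{\sum}^*\Phi(n)=\frac{\pi^*}{\varphi(W)}\bigl(\E\Phi+O(L^{-3})\bigr).
\]
\end{Lemma}
\begin{Proof}
Both $F$ and $F_h$ are combinations of the $\Psi_\rr$ with coefficients of
modulus at most $2$. Only tuples with at most $K$ entries greater than $1$
occur. They have $q(\rr)\le X^{3\theta}$ in $F$ and $q(\rr)\le X^{4\theta}$ in
$F_h$.

Expand $\Phi$ into products $\Theta$ of two or four of the $\Psi_\rr$. Such a
product is periodic modulo the least common multiple $d$ of the $q(\rr)$. We
have $d\le X^{12\theta}$, so $Wd\le X^{1/3}$; also $(W,d)=1$ and
$p_0\nmid Wd$. Since $|\psi_p|\le1$ and $\sum_\ell|\psi_p(\ell+h)|=2$, where
$\ell$ runs over the reduced classes modulo $p$, the sum of $|\Theta|$ over the
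reduced classes modulo $d$ is at most $2^{\omega(d)}$. Therefore
\[
\Bigl|{\sum}^*\Theta(n)-\frac{\pi^*}{\varphi(W)}\E\Theta\Bigr|\le2^{\omega(d)}E(Wd).
\]
At most $(k+1)^K(K+1)^{\omega(d)}$ of the tuples that occur have
$q(\rr)\mid d$. So the total error is at most
\begin{equation}\label{err}
L^{O(K)}\sum_{d\in\mathcal N,\ d\le X^{12\theta}}\bigl(2(K+1)^4\bigr)^{\omega(d)}E(Wd).
\end{equation}
We apply the Cauchy--Schwarz inequality, using $E(Wd)\ll X/\varphi(d)$ in one
factor and Lemma \ref{BV} in the other. This bounds \eqref{err} by
\[
X\exp\bigl(O(K^8\log L)-\tfrac12c_0\sqrt L\bigr).
\]
This suffices, since $K^8\le L^{2/5}$ and $W\le\exp(2L^{1/3})$.
\end{Proof}

\smallskip
We can now prove Theorem \ref{main}. Lemmas \ref{second} and \ref{transfer}
give
\[
{\sum}^*\Bigl(F(n)^2-\sum_{h\in S}F_h(n)^2\Bigr)\ge\frac{\pi^*}{4\varphi(W)} .
\]
If $n\notin\A(H)$, then $n+h$ is prime for some $h\in S$, and by \eqref{agree}
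the summand is not positive. Hence the sum of $F(n)^2$ over the primes
$n\in\A(H)$ in the class $n_0$ is at least $\pi^*/(4\varphi(W))$. By the
Cauchy--Schwarz inequality and Lemmas \ref{fourth} and \ref{transfer}, the
number of these primes is at least
\[
\frac{\pi^*}{16\,\varphi(W)\,(\exp(K^2)+1)} .
\]
We sum over $n_0$ and use $\pi^*\ge X/(3L)$. Theorem \ref{main} follows with
$C=3\kappa$.

For Corollary \ref{empty} we apply Theorem \ref{main} with $2\lambda$. If
$p\in\A(2H)$, then every integer $m\in[p-2H,p-H)$ lies in $\B(H)$. Each such
range contains at least $L/2$ integers, and the ranges for different $p$ are
disjoint.

For Corollary \ref{moments} we take $\lambda=\max(1,C^{-1}\log\alpha)$, with
$C$ as in Theorem \ref{main}. Then $e^{C\lambda}\le e^C\alpha$, so the primes
in $\A(H)$ contribute at least
$\lambda^\alpha\exp(-e^C\alpha)XL^{\alpha-1}$ to the sum.

\section{Proof of Theorem \ref{limit}}

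We keep the notation $L=\log X$ and $H=\lambda L$. We shall divide the primes
near $z$ into $J$ blocks, each of which removes about half of the shifts. The
first lemma is the combinatorial form of the construction.

For $x\in\{0,1\}^{N\times J}$ and a set $T$ of positions $(i,j)$, write
\[
x^T=\prod_{(i,j)\in T}x_{i,j},\qquad \|T\|=\sum_{(i,j)\in T}2^{-j}.
\]

\begin{Lemma}\label{cube}
There is an absolute constant $C_1$ with the following property. Let $A'\ge1$,
let $J\ge1$ and $M\ge C_1A'J$ be integers, and put $N=2^JM$. Then there is a
function $w:\{0,1\}^{N\times J}\to[0,2]$ such that
\begin{itemize}
\item[(a)] $\sum_x(w(x)-1)x^T=0$ whenever $\|T\|\le A'$;
\item[(b)] $w(x)=0$ unless some row of $x$ consists entirely of ones.
\end{itemize}
\end{Lemma}
\begin{Proof}
For an array $y$ let $y_j$ be its $j$-th column. For $0\le j\le J$ let $S_j$ be
the set of rows $i$ with $y_{i,l}=1$ for all $l>j$. Put $N_j=|S_j|$ and
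$M_j=2^jM$, so that $N_J=M_J$. For $j\ge1$ put $\Delta_j=N_{j-1}-N_j/2$. We
call the column $j$ \emph{deviant} if
\[
\tfrac12M_j\le N_j\le\tfrac32M_j\qquad\text{and}\qquad
|\Delta_j|\ge3\sqrt{M_j\log M_j}.
\]
This property depends only on the columns $l\ge j$. Let $\mathcal Y$ be the set
of arrays with $N_0=0$.

\smallskip
\emph{Arrays in $\mathcal Y$ have large deviations.} We have
\[
\frac{N_{j-1}}{M_{j-1}}-1=2\sum_{l\ge j}\frac{\Delta_l}{M_l}.
\]
For $y\in\mathcal Y$ let $j_0$ be the largest $j$ for which the left side
exceeds $1/2$ in absolute value. Then $M_j/2\le N_j\le3M_j/2$ for all
$j\ge j_0$, and $\sum_{j\ge j_0}|\Delta_j|/M_j>1/4$. The columns that are not
deviant contribute at most $3\sum_j\sqrt{\log M_j/M_j}\le1/8$ to this sum, as
$M$ is large. By the Cauchy--Schwarz inequality,
\begin{equation}\label{energy}
\sum_{j\text{ deviant}}\frac{\Delta_j^2}{M_j^2}>\frac1{64J}\qquad(y\in\mathcal Y).
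\end{equation}

\smallskip
\emph{Correcting one column.} Let $j$ be deviant for $y$. Write $s=N_j$,
$\Delta=|\Delta_j|$ and $d=d_j=\lfloor\Delta^2/(16s)\rfloor$, so that
$1\le d\le\Delta/32$. Among the entries of $y_j$ in the rows $S_j$, the more
frequent symbol occurs $s/2+\Delta$ times. Let $\nu_t$ be the law of the column
obtained by changing $t$ of these $s/2+\Delta$ entries, chosen uniformly at
random.

The $\nu_t$-mean of a polynomial of degree at most $d$ in the entries of the
column is a polynomial in $t$ of degree at most $d$. Indeed, $e$ given entries
among the $s/2+\Delta$ all remain unchanged with probability
$\binom{s/2+\Delta-t}{e}/\binom{s/2+\Delta}{e}$, and the other entries do not
change.

Take the nodes
\[
t_l=\lceil\Delta/2\rceil+l\lfloor\Delta/(4d)\rfloor\qquad(0\le l\le d).
\]
They lie in $[\Delta/2,\Delta]$ and are at least $\Delta/(8d)$ apart. Let
$\beta_l$ be the Lagrange coefficients that give the value at $t=0$. The signed
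measure $\rho_{y,j}=\sum_l\beta_l\nu_{t_l}$ agrees with the point mass
$\delta_{y_j}$ on polynomials of degree at most $d$, and
\[
\sum_l|\beta_l|\le\sum_l\frac{(8d)^d}{l!\,(d-l)!}=\frac{(16d)^d}{d!}\le e^{4d}
\le\exp\Bigl(\frac{\Delta^2}{4s}\Bigr).
\]

Now fix the columns $l>j$ of $y$, and fix a column $v\in\{0,1\}^N$. By symmetry
under permutations of $S_j$, the sum of $\nu_{t_l}(v)$ over all $y_j$ with a
given value of $\Delta_j$ is at most
\[
\binom{s}{s/2+\Delta}\Big/\binom{s}{s/2+\Delta-t_l}
\le\exp\Bigl(-\frac{\Delta^2-(\Delta-t_l)^2}{s}\Bigr)
\le\exp\Bigl(-\frac{3\Delta^2}{4s}\Bigr).
\]
Here we used that the ratio of the binomial coefficients at $s/2+e+1$ and
$s/2+e$ is at most $\exp(-(2e+1)/s)$ for $e\ge0$. There are at most $s+1$
values of $\Delta_j$, and $\Delta^2/(2s)\ge3\log M_j$. Hence
\begin{equation}\label{column}
\sum_{y_j:\ j\text{ deviant}}|\rho_{y,j}(v)|\le(s+1)M_j^{-3}\le2M_j^{-2}.
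\end{equation}

\smallskip
\emph{Correcting all columns.} For $y\in\mathcal Y$ define the signed product
measure
\[
\sigma_y=\bigotimes_{j\text{ deviant}}(\delta_{y_j}-\rho_{y,j})\ \otimes
\bigotimes_{j\text{ not deviant}}\delta_{y_j}.
\]
If $\sum_x\sigma_y(x)x^T\ne0$, then $T$ has more than $d_j$ elements in every
deviant column $j$. By \eqref{energy} this forces
\[
\|T\|>\sum_{j\text{ deviant}}2^{-j}\frac{\Delta_j^2}{16N_j}
\ge\frac M{24}\sum_{j\text{ deviant}}\frac{\Delta_j^2}{M_j^2}
>\frac{M}{1536J}\ge A'.
\]
So $\sigma_y$ annihilates every $x^T$ with $\|T\|\le A'$.

Expand $\delta_y-\sigma_y$ according to the nonempty set of columns in which
$\rho_{y,j}$ is chosen. For each such set, sum over $y_1,y_2,\dots,y_J$ in this
order. The factor in column $j$ depends only on the columns $l\ge j$, so
\eqref{column} can be applied at each chosen column. For every $x$ we obtain
\[
\sum_{y\in\mathcal Y}|(\delta_y-\sigma_y)(x)|\le\prod_{j}(1+2M_j^{-2})-1\le\frac12 .
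\]
By the contraction principle there is a function $\phi:\mathcal Y\to[-2,2]$
with
\[
\phi(x)=1+\sum_{y\in\mathcal Y}\phi(y)(\delta_y-\sigma_y)(x)\qquad(x\in\mathcal Y).
\]
Put $w=1-\sum_{y\in\mathcal Y}\phi(y)\sigma_y$. Then (a) holds, and $w$
vanishes on $\mathcal Y$, which is (b). For $x\notin\mathcal Y$ we have
$w(x)=1+\sum_y\phi(y)(\delta_y-\sigma_y)(x)\in[0,2]$.
\end{Proof}

Put $z_j=z^{2^{-j}}$. We call an integer $h\in[1,H]$ \emph{alive} if $n+h$ has
no prime factor up to $z_J$.

\begin{Lemma}\label{alive}
There is an absolute constant $c_1>0$ with the following property. Fix
$\lambda$, $J$ and an integer $N$ with $1\le N\le c_1\lambda2^J$. The
probability that fewer than $N$ shifts are alive is at most $e^{-N/4}+o(1)$,
both under $\Pp$ and under $\Pp(\,\cdot\mid n\text{ sifted})$.
\end{Lemma}
\begin{Proof}
Under either measure the residues of $n$ modulo different primes are
independent. They are uniform on all classes or on the reduced classes,
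respectively. Whatever the residues modulo the primes $p\le H^{1/3}$ may be,
Lemma \ref{sieve} shows that $\gg H/\log H$ shifts survive these primes. Fix
these residues.

Let $Y$ be the number of those shifts that also survive the primes in
$(H^{1/3},H]$. Its mean is $\gg H/\log H$. Changing the residue modulo one
prime $p$ changes $Y$ by at most $2H/p$. By the Efron--Stein inequality
\cite{ES}, the variance of $Y$ is at most
$\sum_{p>H^{1/3}}(2H/p)^2\ll H^{5/3}$. So $Y\ge2c_1H/\log H$ with probability
$1-o(1)$, for a suitable absolute constant $c_1$. Fix the residues modulo
these primes too, and suppose that this inequality holds.

Put
\[
\varrho=\prod_{H<p\le z_J}\Bigl(1-\frac1p\Bigr)\sim e^\gamma2^J\frac{\log H}{L}.
\]
Then $Y\varrho\ge2N$, so we can select $\lfloor2N/\varrho\rfloor$ of the
surviving shifts. They lie in distinct nonzero classes modulo each $p>H$. For
fixed $e$, any $e$ of them are therefore all alive with probability
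$(1+o(1))\varrho^e$. By the method of moments, the number of selected shifts
that are alive converges in law to a Poisson variable of mean $2N$. Such a
variable is less than $N$ with probability at most $(2/\exp(1))^N\le\exp(-N/4)$.
\end{Proof}

We now prove the second assertion of Theorem \ref{limit}. Take
\[
A'=3A,\qquad M=\lfloor c_1\lambda\rfloor,\qquad
J=\Bigl\lfloor\frac{M}{C_1A'}\Bigr\rfloor,\qquad N=2^JM,
\]
and let $w$ be given by Lemma \ref{cube}. Since $\lambda/A$ is large, we have
$J\ge1$ and $J\gg\lambda/A$. All these parameters are fixed as $X\to\infty$.

If fewer than $N$ shifts are alive, put $\Omega(n)=1$. Otherwise let
$h_1,\dots,h_N$ be the first $N$ alive shifts. Let $x_{i,j}=1$ if $n+h_i$ has
no prime factor in $(z_j,z_{j-1}]$, let $x_{i,j}=0$ if it has one, and put
$\Omega(n)=w(x)$. We let $\mm$ be the probability measure whose density with
respect to $\Pp$ is proportional to $\Omega$.

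To prove \eqref{order}, let $\mathcal E$ be one of the events considered there,
with $\Pp(\mathcal E)>0$. We claim that the mean of $\Omega$ on $\mathcal E$ is
$1+O(L^{-B})$. Condition on $\mathcal E$ and on the residues modulo the primes
up to $z_J$. We may suppose that at least $N$ shifts are alive. The remaining
residues are independent. They are fixed for $p\mid q$, and uniform on
$p-|\mathcal H|$ classes for $p\nmid q$.

Let $T$ be the set of $(i,j)$ such that either $h_i\in\mathcal H$, or some
prime $p\mid q$ in $(z_j,z_{j-1}]$ divides $\ell+h_i$. The entries of $x$ on
$T$ are determined by the conditioning. A prime $p\mid q$ in $(z_j,z_{j-1}]$
accounts for at most one pair, and $2^{-j}\le\log p/\log z$. Hence
\[
\|T\|\le|\mathcal H|+\frac{\log q}{\log z}\le(1+e^\gamma)A\le A'.
\]
The columns of $x$ are independent. Let $I$ be a set of rows with
$(i,j)\notin T$ for all $i\in I$. By the prime number theorem with its
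classical error term, $x_{i,j}=1$ for all $i\in I$ with probability
\[
\prod_{\substack{z_j<p\le z_{j-1}\\ p\nmid q}}\Bigl(1-\frac{|I|}{p-|\mathcal H|}\Bigr)
=2^{-|I|}+O(L^{-B}).
\]
There are boundedly many entries. By inclusion--exclusion, the entries outside
$T$ are therefore uniformly distributed up to an error $O(L^{-B})$ in total
variation. Applying Lemma \ref{cube}(a) to the subsets of $T$ shows that $w$
has mean $1$ on the arrays with any prescribed entries on $T$. This proves the
claim. The case $q=1$, $\mathcal H=\emptyset$ gives the normalizing factor, and
\eqref{order} follows.

By Lemma \ref{cube}(b), $\Omega$ vanishes on $\mathcal V_\lambda$ unless fewer
than $N$ shifts are alive, and in that case $\Omega=1$. We use Lemma
\ref{alive}, together with \eqref{order} for $q=1$ and $\mathcal H=\{0\}$. Both
$\mm(\mathcal V_\lambda)$ and $\mm(\mathcal V_\lambda\mid n\text{ sifted})$ are
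then at most $e^{-N/4}+o(1)$. Since $N\gg\lambda2^J$, $J\gg\lambda/A$ and
$\lambda/A$ is large, this is at most $\exp(-\lambda e^{c\lambda/A})$ for large
$X$.

It remains to prove the first assertion. Let $\mm$ have order $A\ge1$. We
repeat the argument of Section 3 with the measure
$\mm(\,\cdot\mid n\text{ sifted})$ in place of the uniform measure on the
primes in $(X/2,X]$. Lemmas \ref{orth}, \ref{second} and \ref{fourth} do not
involve this measure. The identity \eqref{agree} holds whenever $n+h$ is
sifted, since $X^\theta<z$. By \eqref{order}, each reduced class modulo $Wd$
has probability $(1+O(L^{-B}))/\varphi(Wd)$. So the error corresponding to
\eqref{err} is
\[
\ll L^{O(K^4)-B}/\varphi(W).
\]
As $K$ is now fixed and $B$ is arbitrary, the analogue of Lemma \ref{transfer}
holds. The rest of the proof is unchanged and gives
$\mm(\mathcal V_\lambda\mid n\text{ sifted})\ge\exp(-e^{C\lambda})$. This
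completes the proof of Theorem \ref{limit}.

\end{document}
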